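\documentclass[reqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cX}{{\mathcal X}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}

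\begin{document}
\title[The Ten Martini Problem for general analytic potentials]
{Kotani theory, complex frequencies, and the Ten Martini Problem for general analytic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every non-constant real analytic potential, the one-frequency Schr\"odinger operator has Cantor spectrum for all but countably many frequencies. This is sharp: we construct analytic potentials whose spectrum contains an interval for infinitely many irrational frequencies. The regime of positive Lyapunov exponents was recently settled by Ge, Jitomirskaya and You. We treat the regime of zero exponents, with no assumption on the size, symmetry or acceleration of the potential. The proof extends Kotani theory to all frequency derivatives of the $m$-function and continues collapsed gaps to imaginary frequencies, where an oscillation theorem is available.
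\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\T=\R/\Z$ and $v\in C^\omega(\T,\R)$. We consider the operators
\begin{equation}\label{sch}
(H_{v,\alpha,x}u)_n=u_{n+1}+u_{n-1}+v(x+n\alpha)u_n,\qquad n\in\Z,
\end{equation}
on $\ell^2(\Z)$. For irrational $\alpha$ the spectrum $\Sigma_{v,\alpha}$ does not depend on $x$ and has no isolated points \cite{as}, so it is a Cantor set unless it contains an interval. We denote the Lyapunov exponent by $L(\alpha,E)$.

The ten martini problem asks for Cantor spectrum at every irrational frequency. For the almost Mathieu operator, $v=2\lambda\cos2\pi x$, it was solved by Avila and Jitomirskaya \cite{aj}, after the work of Choi, Elliott and Yui \cite{cey} and Puig \cite{puig}. Ge, Jitomirskaya and You \cite{gjy1} were the first to solve it for other analytic potentials. They treated even trigonometric polynomials under the {\it type I} condition, which requires the complexified Lyapunov exponent to have the smallest possible slope after its first turning point. They also put forward the conjecture that no condition on a non-constant analytic $v$ is needed.

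Much has been learned since. The theorem of \cite{gjy1} now holds for all analytic type I operators \cite{gjy2}, and it has dry versions at supercritical and subcritical type I energies \cite{lxz,ge}. In the region $L>0$ the type I condition is unnecessary. There Goldstein and Schlag \cite{gs} had proved Cantor spectrum for almost every $\alpha$, and Ge, Jitomirskaya and You \cite{gjy3} have now proved it for every irrational $\alpha$; Han, Schlag and Yang \cite{hsy} give another proof for Diophantine $\alpha$. In the opposite direction, Argentieri and Avila \cite{aa} have announced small analytic potentials whose spectrum contains an interval, so the conjecture has to be modified.

What remains is the region $L=0$ without the type I condition. The results available there, such as \cite{eli,aj1}, fix the frequency and concern typical potentials. For a given $v$ it was, to our knowledge, not known whether the spectrum is a Cantor set even for almost every $\alpha$. The natural question is how large the following set can be.

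\begin{Definition}
The {\it exceptional set} of $v$ is
$$
\cX(v)=\{\alpha\in(0,1)\setminus\Q:\ \Sigma_{v,\alpha}\text{ is not a Cantor set}\}.
$$
\end{Definition}

\begin{Theorem}\label{main}
For every non-constant $v\in C^\omega(\T,\R)$, the set $\cX(v)$ is at most countable.
\end{Theorem}

In view of \cite{gjy3}, this is a consequence of the following statement about zero exponents.

\begin{Theorem}\label{zero}
Let $v\in C^\omega(\T,\R)$ be non-constant. For all but countably many irrational $\alpha$, the set $\{E\in\R: L(\alpha,E)=0\}$ has empty interior.
\end{Theorem}

The word ``countable'' in Theorem \ref{main} cannot be replaced by ``finite''. Let $C^\omega_h(\T,\R)$ be the space of real functions on $\T$ with a bounded holomorphic extension to $S_h=\{|\Im x|<h\}$, with the supremum norm $\|\cdot\|_h$.

\begin{Theorem}\label{sharp}
For any $h>0$ and $0<\gamma<1$ there is $\lambda_0>0$ with the following property. For any $0<\lambda<\lambda_0$ and $\varepsilon>0$ there is a non-constant $v\in C^\omega_h(\T,\R)$ such that $\|v-2\lambda\cos2\pi(\cdot)\|_h<\varepsilon$ and the closure of $\cX(v)$ has Lebesgue measure at least $1-\gamma$. In particular, $\cX(v)$ is infinite.
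\end{Theorem}

\begin{Remark}
The discovery that $\cX(v)$ can be nonempty is due to Argentieri and Avila \cite{aa}, whose result we know from the accounts in \cite{gjy2,gjy3}. The point of Theorem \ref{sharp} is that one potential serves infinitely many frequencies. There is no conflict with the stability theorem of \cite{gjy2}, which requires the strip to reach beyond the first turning point $\frac1{2\pi}\ln\frac1\lambda$.
\end{Remark}

The proof of Theorem \ref{zero} has two ingredients, both concerning {\it complex} frequencies. For $\alpha$ in the upper half plane $\HH$, consider the unbounded operator
\begin{equation}\label{dual}
(T_\alpha\psi)(x)=\psi(x+\alpha)+\psi(x-\alpha)+v(x)\psi(x)
\end{equation}
on $L^2(\R/2\Z)$. If $k$ is large and $\Im\alpha>\frac{\ln k}k$, it has exactly two eigenvalues $E_k^\pm(\alpha)$ near $2\cos\pi k\alpha$, counted with multiplicity, and
$$
\Delta_k(\alpha)=\big(E_k^+(\alpha)-E_k^-(\alpha)\big)^2
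$$
is holomorphic in this half plane (see Section \ref{predual}). One may think of $\Delta_k$ as the squared length of the gap with label $k$. For a nonempty open interval $I\subset\R$, let
$$
\cK_I=\{\alpha\in\R\setminus\Q:\ L(\alpha,E)=0\text{ for all }E\in I\}.
$$

\begin{Theorem}\label{collapse}
Let $v\in C^\omega(\T,\R)$, and let $\alpha_0$ be a non-isolated point of $\cK_I$. Then there is a nonempty open arc $U\subset\T$ such that $\Delta_k\equiv0$ for all sufficiently large $k$ with $k\alpha_0/2\in U$.
\end{Theorem}

\begin{Theorem}\label{open}
If $v\in C^\omega(\T,\R)$ is non-constant, then $\{k:\Delta_k\not\equiv0\}$ has positive lower density in $\N$.
\end{Theorem}

\subsection{Further remarks}
The proofs of Theorems \ref{zero}--\ref{open} use only classical facts. The preprint \cite{gjy3} is used once, to pass from Theorem \ref{zero} to Theorem \ref{main}.

Theorem \ref{main} does not locate the exceptional frequencies. In particular, it does not replace the all-frequency theorems of \cite{gjy1,gjy2} within the type I class. The potentials of Theorem \ref{sharp} are constructed only in a finite strip, and we do not know whether $\cX(v)$ is empty for every non-constant trigonometric polynomial.

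\subsection{Structure of the rest of the paper}
Section \ref{strategy} outlines the argument and Section \ref{pre} collects the background. Section \ref{kot} develops Kotani theory for frequency derivatives. Theorems \ref{collapse} and \ref{open} are proved in Sections \ref{scollapse} and \ref{sopen}, and they are combined in Section \ref{smain}. Section \ref{ssharp}, which can be read independently, proves Theorem \ref{sharp}.

\section{The strategy}\label{strategy}

As in \cite{aj,gjy1}, we start from Kotani theory: if $L$ vanishes on $I$, the $m$-function continues holomorphically across $I$, and all gaps in $I$ are collapsed. In Puig's argument \cite{puig}, a collapsed gap produces a double eigenvalue of the Aubry dual. For type I operators this is already a contradiction \cite{gjy1}. In general double eigenvalues do occur, for instance if $v$ has period $1/2$, so one has to show that there cannot be too many of them. We do this by moving the frequency, in three steps.

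\begin{enumerate}
\item If $\alpha_0$ is not isolated in $\cK_I$, then every $\alpha$-derivative of the $m$-function at $\alpha_0$ continues across $I$. The Taylor series in $\delta=\alpha-\alpha_0$ may diverge, but a suitable truncation solves the Riccati equation up to an error $e^{-c/|\delta|}$, also for complex $\delta$.

\item Let $k$ be a large label of a gap in $I$. Using this approximate solution, we follow the pair $E_k^\pm(\alpha)$ down to $\alpha_0$ and find that its splitting is at most $Ce^{-c/|\delta|}$ in a region tangent to the real axis. A nonzero holomorphic function cannot decay that fast there, so $\Delta_k\equiv0$.

\item For $\alpha=i\sigma$, the operator $T_\alpha$ is self-adjoint, and $\sigma\to0$ is a semiclassical limit. The wells of $v$ open at least $c/\sigma$ gaps. An oscillation theorem shows that these gaps keep their labels as $\sigma$ grows.
\end{enumerate}

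Thus the points $k\alpha_0/2$ avoid an arc when $k$ runs over a set of positive density that depends only on $v$. Only countably many $\alpha_0$ have this property.

Complex frequencies and quasianalyticity have a long history in small divisor problems; see Herman \cite{her} and Marmi and Sauzin \cite{ms}. The oscillation theorem in step (3) follows the Gantmacher--Krein method for totally positive kernels \cite{kar}.

\section{Preliminaries}\label{pre}

We write $e(t)=e^{2\pi it}$ and $\|t\|_{\T}=\dist(t,\Z)$ for real $t$. The letters $c,C$ denote positive constants that may change from line to line. We will use the elementary inequality
\begin{equation}\label{expineq}
|e^z-1|\ge c\min\{1,\dist(z,2\pi i\Z)\},\qquad z\in\C.
\end{equation}

\subsection{The Lyapunov exponent}
Let $\alpha$ be irrational and let $N_\alpha$ be the integrated density of states. The Lyapunov exponent is nonnegative, and it is continuous in $E$ \cite{bj}. It is given by the Thouless formula \cite{as},
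$$
L(\alpha,E)=\int\ln|E-t|\,dN_\alpha(t),\qquad E\in\C.
$$

\begin{Theorem}[{\cite[Theorem 1.1]{gjy3}}]\label{super}
Let $v\in C^\omega(\T,\R)$ be non-constant and $\alpha$ irrational. Then $\Sigma_{v,\alpha}\cap\overline{\{E\in\R:L(\alpha,E)>0\}}$ is empty or a Cantor set.
\end{Theorem}

\subsection{The $m$-function and Kotani theory}
Let $H^+_{\alpha,x}$ be the restriction of \eqref{sch} to $n\ge0$. For real $\alpha,x$ and nonreal $E$, let $m(\alpha,E,x)$ be the $(0,0)$ entry of $(E-H^+_{\alpha,x})^{-1}$. Then $\Im m$ and $\Im E$ have opposite signs, and
\begin{equation}\label{ric}
m(\alpha,E,x)\big(E-v(x)-m(\alpha,E,x+\alpha)\big)=1.
\end{equation}
For irrational $\alpha$ and $E\in\HH$ we have, with principal branches,
\begin{equation}\label{floq}
\int_\T\log\frac1{m(\alpha,E,x)}\,dx=\int\log(E-t)\,dN_\alpha(t).
\end{equation}
Indeed, both sides are holomorphic, have real part $L(\alpha,E)$ \cite{sim}, and equal $\log E+o(1)$ at infinity. Set
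\begin{equation}\label{defM}
M(\alpha,E,x)=\begin{cases}
m(\alpha,E,x),&\Im E>0,\\
1/m(-\alpha,E,x-\alpha),&\Im E<0.
\end{cases}
\end{equation}
By \eqref{ric}, the second line equals $E-v(x-\alpha)-m(-\alpha,E,x-2\alpha)$.

\begin{Theorem}[\cite{kot,sim}; see also \cite{aj}]\label{kotani}
If $\alpha\in\cK_I$, then for almost every $x$ the function $M(\alpha,\cdot,x)$ extends holomorphically across $I$.
\end{Theorem}

The usual formulation is the reflectionless identity $M(\alpha,E+i0,x)=M(\alpha,E-i0,x)$ for almost every $(E,x)\in I\times\T$. Since $\Im M<0$ in both half planes, Theorem \ref{kotani} follows from it by applying Morera's theorem and the maximum principle to $(M+i)/(M-i)$.

\subsection{Aubry duality at complex frequencies}\label{predual}
Let $\sigma=\Im\alpha>0$. The precise meaning of \eqref{dual} is $T_\alpha=D_\alpha+v$, where $D_\alpha$ is diagonal in the basis $e(kx/2)$, $k\in\Z$, with entries
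$$
d_k=2\cos\pi k\alpha,\qquad 2\sinh\pi|k|\sigma\le|d_k|\le2\cosh\pi k\sigma .
$$
Its domain consists of the $2$-periodic functions in the Hardy space $H^2$ of the strip $S_\sigma$. The restrictions of $T_\alpha$ to even and to odd $k$ are the Aubry duals of \eqref{sch} at the phases $0$ and $\alpha/2$.

By the Neumann series, the spectrum of $T_\alpha$ lies within $\|v\|_\infty$ of $\{d_k\}$, and outside this region the resolvent is compact and locally holomorphic in $\alpha$. So $T_\alpha$ is a holomorphic family with compact resolvent \cite[Chapter VII]{kato}. If a contour avoids the spectrum of $T_{\alpha_1}$, then for $\alpha$ near $\alpha_1$ the associated Riesz projection $P(\alpha)$ has constant finite rank, and
\begin{equation}\label{disc}
2\tr\big((T_\alpha P(\alpha))^2\big)-\big(\tr T_\alpha P(\alpha)\big)^2
\end{equation}
is holomorphic. If the rank is two, \eqref{disc} is the squared difference of the two enclosed eigenvalues.

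For $k\ge k_0(v)$, $\sigma>\frac{\ln k}k$ and $j\ne\pm k$, we have
\begin{equation}\label{sep}
|d_j-d_k|\ge\pi\sigma e^{\pi(k-1)\sigma}-2\ge k>2\|v\|_\infty+2 .
\end{equation}
The circle $|E-d_k|=\|v\|_\infty+1$ therefore avoids the spectrum of $D_\alpha+tv$ for $0\le t\le1$, and its Riesz projection has rank two. We define $\Delta_k(\alpha)$ by \eqref{disc} with this circle.

\section{Kotani theory for frequency derivatives}\label{kot}

Throughout Sections \ref{kot} and \ref{scollapse}, $\alpha_0$ is a non-isolated point of $\cK_I$. Constants may depend on $v$, $I$ and $\alpha_0$.

\subsection{The Floquet coordinate}
Let $\Theta_0(E)$ be the function \eqref{floq} for $\alpha=\alpha_0$. Its real part is positive in $\HH$ and tends to zero on $I$. By the reflection principle, $\Theta_0$ extends across $I$, with negative real part below $I$. Fix $E_*\in I$ with $\Theta_0'(E_*)\neq0$. Fix also a disc $D$ centered at $E_*$, of radius $r\le1$, such that $D\cap\R\subset I$ and $\Theta_0$ is injective on $D$. Let $D'$ be the concentric disc of radius $r/2$, and let $\zeta_*=\Theta_0(E_*)\in i\R$.

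\begin{Lemma}\label{coord}
There are $\rho\in(0,1)$ and $\eta_0\in(0,r/2)$ such that $\Theta_0$ has a univalent inverse
$$
\cE:\ \Pi=\{\Re\zeta>-2\rho,\ |\Im(\zeta-\zeta_*)|<2\rho\}\ \longrightarrow\ \Omega=D'\cup\{\Im E>\eta_0\}.
$$
Moreover, $\cE(\zeta)=e^\zeta+O(1)$ uniformly on $\Pi$.
\end{Lemma}

\begin{proof}
The derivative $\Theta_0'(E)=\int(E-t)^{-1}dN_{\alpha_0}(t)$ has negative imaginary part on the convex set $\HH$, so $\Theta_0$ is injective on $\HH$. Considering the sign of $\Re\Theta_0$, we see that it is injective on $\HH\cup D$.

Choose $\rho$ so that $\Theta_0(D')$ contains the closed square with center $\zeta_*$ and side $4\rho$. The preimage of its right side is compact in $\HH$, hence lies in $\{\Im E>\eta_0\}$ for some $\eta_0\in(0,r/2)$. Starting from this preimage, solve $\dot E=1/\Theta_0'(E)$. Along the solutions $\Im E$ increases and $|\dot E|\le C(1+|E|)$, so they exist for all positive times. Their images under $\Theta_0$ are horizontal rays covering the rest of $\Pi$. The last claim follows from $\Theta_0(E)=\log E+O(1/|E|)$.
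\end{proof}

\subsection{Bounds away from the real axis}

\begin{Lemma}\label{gev}
Let $E\notin\R$ and $\eta=\min\{1,|\Im E|\}$. Let $g(\alpha,x)$ be either $m(\alpha,E,x)$ or $m(-\alpha,E,x-2\alpha)$. Then $g\in C^\infty(\R^2)$, and for all $j,l\ge0$,
$$
|\partial_\alpha^j\partial_x^lg|\le C^{j+l+1}(j!)^2\,l!\,\eta^{-2j-l-3},\qquad C=C(v).
$$
\end{Lemma}

\begin{proof}
Let $G_N$ be the resolvent at $E$ of the corresponding operator restricted to $[0,N]$. Put $g_N=G_N(0,0)$ and $g_{-1}=0$, so that $g_N\to g$. Allow $\alpha$ and $x$ to be complex, with $|\Im x|\le c\eta$ and $|\Im\alpha|\le c\eta/(N+2)$. If $c$ is small, the imaginary part of the potential on $[0,N]$ is at most $\eta/2$ in absolute value. Conjugation by $e^{\pm\eta n/16}$ changes the operator by at most $\eta/4$ in norm. Hence
$$
|G_N(n,n')|\le4\eta^{-1}e^{-\eta|n-n'|/16},
$$
and the same holds for $G_{N-1}$. By the resolvent identity, $g_N-g_{N-1}=G_N(0,N)G_{N-1}(N-1,0)$ for $N\ge1$. Thus $|g_N-g_{N-1}|\le C\eta^{-2}e^{-\eta N/8}$ for all $N\ge0$, and at real points Cauchy's estimates give
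$$
|\partial_\alpha^j\partial_x^l(g_N-g_{N-1})|\le C\,j!\,l!\,(c\eta)^{-j-l}(N+2)^j\eta^{-2}e^{-\eta N/8}.
$$
Now sum over $N$, using $(N+2)^j\le j!\,(16/\eta)^je^{\eta(N+2)/16}$.
\end{proof}

\subsection{Extension across the interval}

\begin{Lemma}\label{maxp}
If $g$ is holomorphic in $D$ and $|g(E)|\le B|\Im E|^{-N}$ on $D\setminus\R$, with $N\in\N$, then
$$
|g(E)|\le B\Big(\frac{2r}{r^2-|E-E_*|^2}\Big)^N,\qquad E\in D.
$$
If a sequence of such functions, with the same $B$ and $N$, converges pointwise on $D\setminus\R$, then the limit extends holomorphically to $D$.
\end{Lemma}

\begin{proof}
On the circle $|E-E_*|=r'<r$ we have $|(E-E_*)^2-r'^2|=2r'|\Im E|$. Apply the maximum principle to $((E-E_*)^2-r'^2)^Ng(E)$ and let $r'\to r$. The second claim follows from Montel's theorem.
\end{proof}

\begin{Proposition}\label{jets}
There are $h,C_0>0$ such that, for every $j\ge0$, the function
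$$
a_j(E,x)=\frac1{j!}\,\partial_\alpha^jm(\alpha_0,E,x),\qquad E\in\Omega\cap\HH,\ x\in\R,
$$
extends holomorphically to $\Omega\times S_{3h}$ and satisfies $|a_j|\le C_0^{j+1}j!$ there.
\end{Proposition}

\begin{proof}
By \eqref{defM} and the formula following it, $M$ obeys the bounds of Lemma \ref{gev} for $E\in D\setminus\R$. Let $\alpha\in\cK_I$. By Theorem \ref{kotani}, $M(\alpha,\cdot,x)$ extends to $D$ for a dense set of $x$, and by Lemma \ref{maxp} it does so for all real $x$. Applying Lemma \ref{maxp} to difference quotients in $x$, we obtain the same for each $\partial_x^lM(\alpha,\cdot,x)$.

Put $a_{j,l}(E,x)=\partial_\alpha^j\partial_x^lM(\alpha_0,E,x)/(j!\,l!)$. Choose $\delta_n\to0$, $\delta_n\ne0$, with $\alpha_0+\delta_n\in\cK_I$. On $D\setminus\R$,
$$
a_{j,l}=\lim_{n\to\infty}\delta_n^{-j}\Big(\frac1{l!}\partial_x^lM(\alpha_0+\delta_n,\cdot,x)-\sum_{p<j}a_{p,l}\,\delta_n^p\Big).
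$$
By Taylor's formula, the functions under the limit are bounded by $C^{j+l+1}j!\,|\Im E|^{-2j-l-3}$. Induction on $j$ and Lemma \ref{maxp} show that each $a_{j,l}(\cdot,x)$ extends to $D$, and that
$$
|a_{j,l}(E,x)|\le C_1^{j+l+1}j!
$$
on $D'$. On $\{\Im E>\eta_0\}$ this bound follows directly from Lemma \ref{gev}. The series $\sum_la_{j,l}(E,x)y^l$, $|y|<1/(2C_1)$, now define $a_j(E,x+y)$. They are compatible for different real $x$, by analytic continuation from $E\in\Omega\cap\HH$.
\end{proof}

We decrease $h$ and increase $C_0$ so that $v\in C^\omega_{3h}(\T,\R)$ and $C_0>1/h$.

\section{Collapsed gaps at complex frequencies. Proof of Theorem \ref{collapse}}\label{scollapse}

\subsection{An approximate solution of the Riccati equation}
Let $\alpha=\alpha_0+\delta$, with $\delta\ne0$ complex and small. Put $c_0=1/(16eC_0)$ and $J=\lfloor8c_0/|\delta|\rfloor$. For $\zeta\in\Pi$ and $E=\cE(\zeta)$, define
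$$
A(x)=\sum_{j=0}^Ja_j(E,x)\delta^j,\qquad \mu(x)=E-v(x)-A(x+\alpha),\qquad R=\mu A-1 .
$$

To estimate $R$, keep $J$ fixed and replace $\delta$ by a variable $t$ with $|t|\le1/(2C_0J)$. The $j$-th term of $A$ is then at most $C_02^{-j}$, so $|R|\le C(1+|E|)$ on $S_{2h}$. Also, $R$ vanishes to order $J+1$ at $t=0$. For $E\in\HH$ and real $x$ this follows by expanding \eqref{ric} at $\alpha_0$, and in general it follows by analytic continuation. Since $2C_0J|\delta|\le1/e$, the Schwarz lemma gives
\begin{equation}\label{Rsmall}
|R(x)|\le C(1+|E|)e^{-8c_0/|\delta|},\qquad x\in S_{2h}.
\end{equation}

Next, let $\mu_0(x)=E-v(x)-a_0(E,x+\alpha_0)$. By \eqref{ric}, $1/\mu_0=a_0$, which is bounded. Since $|A-a_0|\le C|\delta|$, we get $|\mu/\mu_0-1|\le C|\delta|$ on $\Pi\times S_{2h}$. In particular $1/\mu$ is bounded. Continue the principal branch of $\log\mu_0$ from $\Re\zeta>0$, $x\in\R$, to $\Pi\times S_{2h}$. It remains $1$-periodic in $x$, and its mean is $\zeta$ by \eqref{floq}. We set $\log\mu=\log\mu_0+\log(\mu/\mu_0)$ and $\Theta_\alpha(\zeta)=\int_\T\log\mu\,dx$. Uniformly on $\Pi$,
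\begin{equation}\label{theta}
\Theta_\alpha(\zeta)=\zeta+O(|\delta|),\qquad e^{\Theta_\alpha(\zeta)}=\cE(\zeta)+O(1).
\end{equation}
The second relation holds because $\mu=E+O(1)$.

\subsection{Admissible frequencies}
Since $\alpha_0$ may be Liouville, we need a region that stays away from its good rational approximations.

\begin{Definition}
A frequency $\alpha=\alpha_0+\delta\in\HH$ is {\it admissible} if $\Im\delta\ge|\delta|^2$ and $\dist(n\alpha,\Z)\ge|\delta|/(128n)$ for all $n\ge1$.
\end{Definition}

The frequencies $\alpha_0+i\sigma$, $0<\sigma\le1$, are admissible. The next lemma provides a much larger family.

\begin{Lemma}\label{horo}
There is a holomorphic map $s:\{\Im z>1\}\to\HH$, taking imaginary points to imaginary points, such that $|s(z)-z|\le|z|/2$ and $\alpha_0-1/s(z)$ is admissible for every $z$.
\end{Lemma}

\begin{proof}
Let $\varphi(z)=iz/(z+i)$. On $\HH$ we have $|\varphi(z)|\le\min\{1,|z|\}$. Since $-1/\varphi=i-1/z$, we also have $\Im\varphi\ge|\varphi|^2$. Put $\theta_n=\|n\alpha_0\|_\T$, $r_n=n/\theta_n$, and
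$$
s(z)=z+\sum_{n\ge1}\frac{r_n}{4n^2}\,\varphi\Big(\frac z{r_n}\Big).
$$
The series converges locally uniformly, $s$ preserves the imaginary axis, $|s-z|\le|z|/2$, and $\Im s>1$. So $\delta=-1/s$ satisfies $\Im\delta=|\delta|^2\Im s\ge|\delta|^2$. Fix $n\ge1$. There are four cases.

If $n|\delta|\le\theta_n/2$, then $\dist(n\alpha,\Z)\ge\theta_n-n|\delta|\ge n|\delta|$.

If $2\theta_n\le n|\delta|\le1/4$, then the distance from $n\alpha$ to the integer nearest to $n\alpha_0$ lies in $[n|\delta|/2,3/8]$. Hence $\dist(n\alpha,\Z)\ge n|\delta|/2$.

If $n|\delta|\ge1/4$, then $\dist(n\alpha,\Z)\ge n\Im\delta\ge n|\delta|^2\ge|\delta|/4$.

If $\theta_n/2\le n|\delta|\le2\theta_n$, then $r_n/2\le|s|\le2r_n$. So $|z|\ge r_n/3$ and $|\varphi(z/r_n)|\ge1/4$. It follows that $\Im s\ge r_n/(64n^2)\ge|s|/(128n^2)$, and $\dist(n\alpha,\Z)\ge n\Im\delta\ge|\delta|/(128n)$.
\end{proof}

\subsection{A quantization condition}
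Let $\Gamma_\alpha=\pi i\alpha\Z+2\pi i\Z$ and $\sigma=\Im\alpha\le1$. Distinct points of $\Gamma_\alpha$ are at least $\pi\sigma$ apart.

\begin{Lemma}\label{quant}
Let $\alpha$ be admissible, with $|\delta|$ sufficiently small. Let $\zeta\in\Pi$ and $\Re\zeta\le8\ln(1/|\delta|)$. If $\cE(\zeta)$ is an eigenvalue of $T_\alpha$, then
$$
\dist(\Theta_\alpha(\zeta),\Gamma_\alpha)\le e^{-c_0/|\delta|}.
$$
\end{Lemma}

\begin{proof}
Write $E=\cE(\zeta)$ and $\Theta=\Theta_\alpha(\zeta)$. By Lemma \ref{coord} and \eqref{theta}, both $|E|$ and $e^{|\Re\Theta|}$ are at most $C|\delta|^{-8}$.

The derivative $\partial_x\log\mu=\mu'/\mu$ is uniformly bounded on $S_{3h/2}$. So the Fourier coefficients $g_n$, $n\neq0$, of $\log\mu$ are at most $Ce^{-3\pi h|n|}$. Put
$$
f(x)=\sum_{n\ne0}\frac{g_n\,e(nx)}{e(n\alpha)-1},\qquad\text{so that}\qquad\log\mu(x)=\Theta+f(x+\alpha)-f(x).
$$
By admissibility and \eqref{expineq}, $|\delta|/|e(n\alpha)-1|\le C|n|$. For fixed $n$ this quotient tends to $0$ with $\delta$, because $\alpha_0$ is irrational. By dominated convergence,
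\begin{equation}\label{fsmall}
\|f\|_h=o(1/|\delta|),
\end{equation}
uniformly in $\zeta$ and in admissible $\alpha$.

Let $\psi$ be an eigenfunction, and put $u=\psi(\cdot-\alpha)$ and $F=\psi-Au$. Both lie in the Hardy space of $2$-periodic functions on $0<\Im x<\sigma$, and $u\ne0$. On the real line, the eigenvalue equation and the definition of $F$ give
$$
F(\cdot+\alpha)=\mu F+Ru,\qquad u(\cdot+\alpha)=\mu^{-1}u+F+\mu^{-1}Ru .
$$
For $\tilde F=e^{-f}F$ and $\tilde u=e^fu$, these equations read
$$
\tilde F(\cdot+\alpha)-e^\Theta\tilde F=e^{-f(\cdot+\alpha)}Ru,\qquad
\tilde u(\cdot+\alpha)-e^{-\Theta}\tilde u=e^{f(\cdot+\alpha)}(F+\mu^{-1}Ru).
$$
Let $b$ be the minimum of $1$ and $\inf_{j\in\Z,\pm}|e^{\pi ij\alpha}-e^{\pm\Theta}|$. By Parseval's identity in $L^2(\R/2\Z)$,
$$
b\|F\|\le e^{2\|f\|_h}\|R\|_h\|u\|,\qquad b\|u\|\le e^{2\|f\|_h}\big(\|F\|+C\|R\|_h\|u\|\big).
$$
Hence $b^2\le Ce^{4\|f\|_h}\|R\|_h\le e^{-6c_0/|\delta|}$, by \eqref{Rsmall} and \eqref{fsmall}. On the other hand, \eqref{expineq} gives $b\ge c|\delta|^8\min\{1,\dist(\Theta,\Gamma_\alpha)\}$.
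\end{proof}

\subsection{Proof of Theorem \ref{collapse}}
Let $U=\{t\in\T:\dist(-2\pi it-\zeta_*,2\pi i\Z)<\rho/4\}$. Let $k$ be large, with $k\alpha_0/2\in U$. Choose $n\in\Z$ such that
$$
\omega(\alpha)=-\pi ik\alpha+2\pi in\in\Gamma_\alpha
$$
satisfies $|\omega(\alpha_0)-\zeta_*|<\rho/4$. Define
$$
V_1=\Big\{\alpha_0+i\sigma:\ 0<\sigma\le\frac{2\ln k}k\Big\},\qquad
V_2=\Big\{\alpha_0-\frac1{s(z)}:\ \Im z>\frac{8\pi k}\rho\Big\}.
$$
By Lemma \ref{horo}, the set $V=V_1\cup V_2$ is connected and consists of admissible frequencies, and $|\delta|\le\rho/(4\pi k)$ on $V_2$. For $\alpha\in V$ we have
$$
|\Im(\omega(\alpha)-\zeta_*)|<\rho/2,\qquad 0<\Re\omega(\alpha)=\pi k\sigma\le7\ln(1/|\delta|).
$$
Since $\sigma\ge|\delta|^2$, the ratio $e^{-c_0/|\delta|}/\sigma$ tends to zero as $k\to\infty$, uniformly on $V$. The constants below do not depend on $k$.

\smallskip
{\it Step 1: an isolated cluster of eigenvalues.}
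By \eqref{theta} and Cauchy's estimate, $|\Theta_\alpha'-1|\le1/10$ on the disc $|\zeta-\omega(\alpha)|\le\rho$. By the contraction principle, this disc contains a unique point $\zeta(\alpha)$ with $\Theta_\alpha(\zeta(\alpha))=\omega(\alpha)$, and $\zeta(\alpha)=\omega(\alpha)+O(|\delta|)$.

If $|\zeta-\zeta(\alpha)|\le2\sigma$, then $|\Theta_\alpha(\zeta)-\omega(\alpha)|\le2.2\sigma$. So every other point of $\Gamma_\alpha$ is at least $0.9\sigma$ away from $\Theta_\alpha(\zeta)$. Lemma \ref{quant} now shows that
\begin{equation}\label{cluster}
|\zeta-\zeta(\alpha)|\le2\sigma\ \text{ and }\ \cE(\zeta)\in\operatorname{spec}T_\alpha
\quad\Longrightarrow\quad|\zeta-\zeta(\alpha)|\le2e^{-c_0/|\delta|}.
\end{equation}
Let $P(\alpha)$ be the Riesz projection of $T_\alpha$ for the Jordan curve $\cE(\{|\zeta-\zeta(\alpha)|=\sigma\})$, and let $\Delta(\alpha)$ be the corresponding quantity \eqref{disc}.

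Fix $\alpha_1=\alpha_0+\delta_1\in V$. Near $\alpha_1$ the truncation order $J$ takes at most two consecutive values. For a fixed order, $\zeta(\alpha)$ is continuous. Changing the order by one changes $A$, and hence $\Theta_\alpha$ and $\zeta(\alpha)$, by $O(e^{-8c_0/|\delta_1|})$. Thus $|\zeta(\alpha)-\zeta(\alpha_1)|\le\frac14\Im\alpha_1$ for $\alpha\in V$ near $\alpha_1$. By \eqref{cluster}, the curve belonging to $\alpha_1$ defines $P(\alpha)$ for all such $\alpha$. Consequently $P$ has constant rank on $V$, and $\Delta$ is locally the restriction of a holomorphic function.

\smallskip
{\it Step 2: the label of the cluster.}
Let $\alpha\in V_1$ and $\sigma>\frac{\ln k}k$. Then $k^\pi\le|e^{\omega(\alpha)}|\le k^{2\pi}$, and by \eqref{theta},
$$
\cE(\zeta(\alpha))=e^{\omega(\alpha)}+O(1)=d_k+O(1).
$$
Recall that $\cE(\zeta)=e^\zeta+O(1)$. So the Jordan curve stays at distance at least $c\sigma k^\pi-C\ge k$ from its interior point $\cE(\zeta(\alpha))$, and it encloses both $E_k^\pm(\alpha)$. By \eqref{cluster}, every enclosed eigenvalue is $d_k+O(1)$. In view of \eqref{sep}, no other eigenvalue is enclosed. Thus $\Delta=\Delta_k$ on this part of $V_1$, and $P$ has rank two on all of $V$.

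\smallskip
{\it Step 3: quasianalyticity.}
For $\alpha\in V_2$, the point $\zeta(\alpha)$ stays in a fixed compact subset of $\Pi$. So \eqref{cluster} gives $|\Delta(\alpha)|\le Ce^{-c_0/|\delta|}$. The function $\Phi(z)=\Delta(\alpha_0-1/s(z))$ is therefore holomorphic in a half plane, and
$$
|\Phi(z)|\le Ce^{-c_0|z|/2}.
$$
A bounded holomorphic function in a half plane that is not identically zero satisfies $\int\ln|\Phi(t+iy)|\frac{dt}{1+t^2}>-\infty$ on horizontal lines \cite[Chapter III]{koo}. Hence $\Phi\equiv0$. In particular, $\Delta$ vanishes on an initial segment of $V_1$. Being real analytic on $V_1$, it vanishes on all of $V_1$. By Step 2, $\Delta_k$ vanishes on a segment, so $\Delta_k\equiv0$. \qed

\section{Open gaps at imaginary frequencies. Proof of Theorem \ref{open}}\label{sopen}

The operator $T=T_{i\sigma}$ is self-adjoint. Let $\lambda_0\le\lambda_1\le\cdots$ be its eigenvalues. They are continuous in $\sigma$. By the min-max principle, they are nondecreasing in $\sigma$, and
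\begin{equation}\label{minmax}
|\lambda_j-2\cosh\pi k\sigma|\le\|v\|_\infty,\qquad j=2k-1,\,2k.
\end{equation}
In particular, $\Delta_k(i\sigma)=(\lambda_{2k}-\lambda_{2k-1})^2$ for $k\ge k_0$ and $\sigma>\frac{\ln k}k$. We call the intervals $[\lambda_{2j},\lambda_{2j+1}]$ {\it bands} and the intervals $(\lambda_{2k-1},\lambda_{2k})$ {\it gaps}.

The operator $K=D_{i\sigma}^{-1}$ is convolution on $\R$ with
\begin{equation}\label{kernel}
\kappa(t)=\frac1{4\sigma}\sech\frac{\pi t}{2\sigma},\qquad\text{since}\qquad\int_\R\kappa(t)e^{ipt/\sigma}dt=\frac1{2\cosh p}.
\end{equation}

\subsection{An oscillation theorem}

\begin{Lemma}\label{sturm}
For any $\sigma>0$ and $j\ge0$, if $\lambda_{2j+1}>\max v$, then $\lambda_{2j}<\lambda_{2j+1}$.
\end{Lemma}

\begin{proof}
Put $n=2j+1$, $\tilde\kappa(x)=\sum_{l\in\Z}\kappa(x+2l)$, and $X=\{0\le x_1<\dots<x_n<2\}$. We claim that
\begin{equation}\label{tp}
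\det\big(\tilde\kappa(x_p-y_q)\big)_{p,q=1}^n>0,\qquad x,y\in X.
\end{equation}
If the determinant vanishes, some nontrivial real combination $g(z)=\sum_qc_q\tilde\kappa(z-y_q)$ vanishes at $x_1,\dots,x_n$. The function $g$ is meromorphic, with $g(z+2)=g(z)$ and $g(z+2i\sigma)=-g(z)$. Modulo $2\Z+2i\sigma\Z$, its poles are the points $y_q+i\sigma$ with $c_q\ne0$, and they are simple. So $g\not\equiv0$, and by the argument principle $g$ has at most $n$ zeros modulo this lattice. But a real periodic function has an even number of real zeros per period, counted with multiplicity. Since $n$ is odd, $g$ has at least $n+1$ zeros, a contradiction. Thus the determinant does not vanish on the connected set $X\times X$. It is nonnegative for $x=y$, as $K$ is positive definite. This proves \eqref{tp}.

Suppose that $\lambda_{2j}=\lambda_{2j+1}=E>\max v$, and let $W=E-v>0$. Let $\nu_0\ge\nu_1\ge\cdots>0$ be the eigenvalues of $B=W^{1/2}KW^{1/2}$, which are also those of $K^{1/2}WK^{1/2}$. The quadratic form of $T-E$ at $K^{1/2}g$ equals that of $1-K^{1/2}WK^{1/2}$ at $g$. Counting negative and null directions, we get $\nu_{2j}=\nu_{2j+1}=1$.

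By \eqref{tp}, the exterior power $\bigwedge^nB$ is an integral operator on $L^2(X)$ with strictly positive kernel. By the Perron--Frobenius--Jentzsch theorem, its top eigenvalue $\nu_0\cdots\nu_{2j}$ is simple. Hence $\nu_{2j}>\nu_{2j+1}$, a contradiction.
\end{proof}

\subsection{Semiclassical estimates}
Since $v$ is non-constant, we can fix a compact interval $\Lambda$ of positive length with
$$
\Lambda\subset\big(\max\{\max v,\ 2+\min v\},\ 2+\max v\big).
$$
In the next two lemmas $\sigma$ is small, and the constants depend only on $v$ and $\Lambda$.

\begin{Lemma}\label{short}
Every $E\in\Lambda$ lies within $C\sigma$ of the spectrum of $T$.
\end{Lemma}

\begin{proof}
Fix a small closed arc around a minimum point of $v$ on which $E-v>2$ for all $E\in\Lambda$. Fix a smooth $1$-periodic $\chi\not\equiv0$ supported in this arc. Choose a real $1$-periodic function $S$, bounded in $C^2$ uniformly in $E$, with $2\cosh S'=E-v$ on the arc. Put $u=\chi e^{iS/\sigma}$ and $g=(E-v)u$. Then
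$$
g(x+t)=g(x)e^{iS'(x)t/\sigma}+O(|t|+t^2/\sigma).
$$
By \eqref{kernel}, $Kg=g/(2\cosh S')+O(\sigma)=u+O(\sigma)$. Hence $\|Kg\|\ge c$, while $(T-E)Kg=(E-v)(u-Kg)=O(\sigma)$.
\end{proof}

\begin{Lemma}\label{thin}
Each band meets $\Lambda$ in a set of measure at most $e^{-c/\sigma}$.
\end{Lemma}

\begin{proof}
For $\theta\in[0,1/2]$, let $b_0(\theta)\le b_1(\theta)\le\cdots$ be the eigenvalues of \eqref{dual}, with $\alpha=i\sigma$, on functions satisfying $\psi(x+1)=e(\theta)\psi(x)$. They are continuous and piecewise analytic \cite[Chapter VII]{kato}. The sequence $(\lambda_j)$ is obtained by merging $(b_j(0))$ and $(b_j(1/2))$. So $\lambda_{2j}$ and $\lambda_{2j+1}$ lie between $b_j(0)$ and $b_j(1/2)$, and the $j$-th band is contained in the range of $b_j$. It suffices to show that $|b_j'(\theta)|\le e^{-c/\sigma}$ at all points of analyticity where $E=b_j(\theta)\in\Lambda$.

Let $\psi=\sum_{\xi\in\theta+\Z}\psi_\xi e(\xi x)$ be a corresponding eigenfunction, normalized in $L^2(0,1)$. Consider
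$$
Y(x)=|\psi(x-i\sigma/2)|^2-|\psi(x+i\sigma/2)|^2=\sum_{\xi,\xi'}2\sinh\big(\pi\sigma(\xi+\xi')\big)\psi_\xi\overline{\psi_{\xi'}}\,e\big((\xi-\xi')x\big).
$$
Its $n$-th Fourier coefficient, multiplied by $2\sinh\pi\sigma n$, equals
$$
\sum_{\xi-\xi'=n}\big(2\cosh2\pi\sigma\xi-2\cosh2\pi\sigma\xi'\big)\psi_\xi\overline{\psi_{\xi'}}.
$$
By the eigenvalue equation, this is the $n$-th coefficient of $(E-v)\psi\cdot\overline\psi-\psi\cdot\overline{(E-v)\psi}=0$. So $Y$ is constant, and first order perturbation theory gives
\begin{equation}\label{current}
b_j'(\theta)=\sum_\xi4\pi\sigma\sinh(2\pi\sigma\xi)|\psi_\xi|^2=2\pi\sigma Y.
\end{equation}

We evaluate $Y$ at a maximum point $x_0\in\R$ of $v$. From $\psi=\kappa*((E-v)\psi)$ we get $\|\psi\|_\infty\le C/\sigma$. Choose $a,\ell>0$ such that $0<E-v(y)\le2(1-2a)$ for all $E\in\Lambda$ and $|y-x_0|\le2\ell$. Since $\int\kappa=1/2$, there is $\tau>0$ such that, for all small $\sigma$,
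\begin{equation}\label{schur}
\int_\R\kappa(x-y)e^{\tau|x-y|/\sigma}(E-v(y))\,dy\le1-a,\qquad|x-x_0|\le\ell .
\end{equation}
Let $w(x)=\exp(\tau\max\{0,\ell-|x-x_0|\}/\sigma)$ and $Q=\sup_\R w|\psi|$. By \eqref{schur}, $Q\le\max\{\|\psi\|_\infty,(1-a)Q\}$, so $Q\le C/\sigma$. The convolution formula for $\psi$ remains valid at $x_0\pm i\sigma/2$, and $|\kappa(t\pm i\sigma/2)|\le\sqrt2\,\kappa(t)$. Using \eqref{schur} again, we obtain
$$
|\psi(x_0\pm i\sigma/2)|\le\sqrt2\,Q/w(x_0)\le C\sigma^{-1}e^{-\tau\ell/\sigma}.
$$
The claim follows from \eqref{current}.
\end{proof}

\subsection{Proof of Theorem \ref{open}}
Let $\sigma$ be small. By \eqref{minmax}, only bands and gaps with index at most $C/\sigma$ can meet $\Lambda$. By Lemma \ref{thin}, the bands cover at most half of $\Lambda$. By Lemma \ref{short}, each gap, as well as $(-\infty,\lambda_0)$, meets $\Lambda$ in a set of measure at most $C\sigma$. So there are at least $c/\sigma$ indices $k\in[k_0,C/\sigma]$ for which the $k$-th gap is nonempty and contained in $\Lambda$.

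Fix such a $k$. By monotonicity, $\lambda_{2k-1}(\sigma')>\max v$ for all $\sigma'\ge\sigma$. Lemma \ref{sturm} then gives
$$
\lambda_{2k-2}(\sigma')<\lambda_{2k-1}(\sigma')\le\lambda_{2k}(\sigma')<\lambda_{2k+1}(\sigma').
$$
By \eqref{disc}, the function $(\lambda_{2k}-\lambda_{2k-1})^2$ is real analytic on $[\sigma,\infty)$. It is nonzero at $\sigma$ and equals $\Delta_k(i\sigma')$ for large $\sigma'$. Hence $\Delta_k\not\equiv0$. Since $\sigma$ was an arbitrary small number, the lower density of such $k$ is at least $c/C$. \qed

\section{Proof of Theorems \ref{main} and \ref{zero}}\label{smain}

The following fact from uniform distribution theory is classical. We include a proof.

\begin{Lemma}\label{dens}
Let $O\subset\N$ have positive lower density, and let $U\subset\T$ be a nonempty open arc. Then only finitely many $t\in\T$ satisfy $kt\notin U$ for all large $k\in O$.
\end{Lemma}

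\begin{proof}
Put $s_N(t)=\frac1N\sum_{k\in O,\,k\le N}e(kt)$. Choose a real trigonometric polynomial $p$ with zero mean such that $p\ge1$ outside $U$, and let $d$ be its degree. If $t$ is as in the statement, summing $p(kt)$ over $k\in O$, $k\le N$, shows that
$$
\max_{1\le l\le d}|s_N(lt)|\ge c\qquad\text{for all large }N,
$$
where $c>0$ does not depend on $t$. For a finite set $Z\subset\T$, the vectors $N^{-1/2}(e(kz))_{k=1}^N$, $z\in Z$, are asymptotically orthonormal. So Bessel's inequality gives $\limsup_N\sum_{z\in Z}|s_N(z)|^2\le1$. If there were infinitely many $t$, we could choose more than $c^{-2}$ of them with pairwise disjoint sets $\{t,2t,\dots,dt\}$. Taking $Z$ to be the union of these sets gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zero}]
It suffices to show that $\cK_I$ is countable for each interval $I$ with rational endpoints. The isolated points of $\cK_I$ form a countable set. By Theorem \ref{open}, the set $O=\{k:\Delta_k\not\equiv0\}$ has positive lower density. If $\alpha_0\in\cK_I$ is not isolated, Theorem \ref{collapse} provides an arc $U$ such that $k\alpha_0/2\notin U$ for all large $k\in O$. We may take $U$ with rational endpoints. By Lemma \ref{dens}, each of these countably many arcs allows only finitely many values of $\alpha_0$ modulo $2$.
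\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\alpha\in\cX(v)$, so that $\Sigma_{v,\alpha}$ contains an open interval $I$. If $L(\alpha,\cdot)$ were positive at a point of $I$, it would be positive on a subinterval by continuity. This is excluded by Theorem \ref{super}. Hence $L(\alpha,\cdot)$ vanishes on $I$, and $\alpha$ belongs to the countable set of Theorem \ref{zero}.
\end{proof}

\section{Infinitely many exceptional frequencies. Proof of Theorem \ref{sharp}}\label{ssharp}

We close the gap with label $k$ by adjusting the $k$-th Fourier coefficient of the potential. To do this for infinitely many frequencies at once, we arrange that different frequencies need disjoint sets of labels. Fix $N\ge1$. In this section the constants depend only on $h$ and $\gamma$, and in particular not on $N$.

\subsection{The frequencies and the labels}
Let $\gamma_1=\gamma/4$ and
$$
\mathrm{DC}=\{\beta\in(0,1):\|k\beta\|_\T\ge\gamma_1k^{-2}\text{ for all }k\ge1\}.
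$$
This set has measure at least $1-\gamma$. Enumerate as $\alpha_i=(\sqrt2+l_i)/n_i$, $i\ge1$, all numbers of this form in $(0,1)$ with $l_i\in\Z$, $n_i\ge1$ an integer, and $\dist(\alpha_i,\mathrm{DC})\le1/n_i$. The closure of $\{\alpha_i\}$ contains $\mathrm{DC}$, so it suffices to make every $\alpha_i$ exceptional. We have
\begin{equation}\label{udc}
\|k\alpha_i\|_\T\ge\frac{\gamma_1}{8k^4},\qquad i,k\ge1.
\end{equation}
Indeed, if $2k^3\le\gamma_1n_i$, then $\|k\alpha_i\|_\T\ge\gamma_1k^{-2}-k/n_i\ge\gamma_1k^{-2}/2$. Otherwise, $\|k\alpha_i\|_\T\ge\|k\sqrt2\|_\T/n_i\ge1/(4kn_i)\ge\gamma_1/(8k^4)$.

The set
$$
G_i=\Big\{t\in(0,1):\ \|t+k\alpha_i\|_\T\ge\frac1{100(1+k^2)}\text{ for all }k\in\Z\Big\}
$$
has measure greater than $0.9$. We inductively choose intervals $I_i=[t_i^-,t_i^+]$, with distinct endpoints in $G_i$, such that the arcs $\pm n_iI_i\subset\T$ have length at most $2^{-i-3}$, are pairwise disjoint, and avoid $\{k\sqrt2:|k|\le N\}\cup\{1/2\}$. At step $i$, this finite set and the earlier arcs form a closed symmetric set $Z$ of measure at most $1/4$. So $\{t\in G_i:n_it\notin Z\}$ has positive measure. As endpoints we take a non-isolated point of this set and another point of it sufficiently close by.

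Let $B_i=\{k\in\Z:-k\alpha_i\in I_i+\Z\}$. If $k\in B_i$, then $-k\sqrt2\in n_iI_i+\Z$. Hence the sets $B_i$ and $-B_i$, $i\ge1$, are pairwise disjoint and do not meet $[-N,N]$.

\subsection{The linearized equation}
Let $X$ be the disjoint union of the closed discs $X_i\subset\C$ with diameters $\frac12I_i$. We regard $\alpha$ as the function on $X$ equal to $\alpha_i$ on $X_i$. Let $\mathcal A_s$ be the Banach algebra of functions $g(\theta,x)=\sum_kg_k(\theta)e(kx)$, with $g_k$ continuous on each disc and holomorphic in its interior, and with norm
$$
|g|_s=\sum_k\sup_X|g_k|\,e^{2\pi s|k|}<\infty .
$$
The shifts $g^\pm(\theta,x)=g(\theta,x\pm\alpha)$ are isometries. Let $\mathcal W_s\subset\mathcal A_s$ be the real Banach space of real functions of $x$ alone with Fourier support in $\bigcup_i(B_i\cup-B_i)$. Put
$$
\cF(f)=e(\theta)e^{f^+-f}+e(-\theta)e^{f^--f}.
$$
We will solve
\begin{equation}\label{bloch}
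\cF(f)+v-E=0
\end{equation}
for $f(\theta,x)$, $v(x)$ and $E(\theta)$ by Newton's method. The linearized operator is factored as in the Lagrangian approach to KAM theory \cite{lm}.

\begin{Lemma}\label{lin}
There is $\varepsilon_0>0$ such that the following holds. Let $2h\le s'<s\le3h$, $|f|_s\le\varepsilon_0$ and $r\in\mathcal A_s$. Then there are $u\in\mathcal A_{s'}$, $w\in\mathcal W_s$, and $\eta\in\mathcal A_s$ independent of $x$, such that
$$
D\cF(f)u+w-\eta+r=0,\qquad|w|_s+|\eta|_s\le C|r|_s,\qquad|u|_{s'}\le C(s-s')^{-6}|r|_s .
$$
\end{Lemma}

\begin{proof}
Multiplying by $e^{2f}$ turns the equation into the system
\begin{equation}\label{system}
e(\theta)Y-e(-\theta)Y^-=-g,\qquad u^+-u=e^{-f-f^+}Y,\qquad\text{where } g=e^{2f}(r+w-\eta).
\end{equation}
The divisors of the first equation are $q_k(\theta)=e(\theta)-e(-\theta-k\alpha)$. The distance from a real point to $\partial X_i$ is attained at an endpoint of the diameter. Since $t_i^\pm\in G_i$, \eqref{expineq} gives $|q_k|\ge c/(1+k^2)$ on $\partial X_i$. If $k\in B_i$, then $q_k$ has exactly one zero $\theta_k$ in $X_i$, and it is simple. If $k\notin B_i$, it has none. Define an operator $\mathcal G$ by setting, on $X_i$,
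$$
(\mathcal Gg)_k=\frac{g_k-g_k(\theta_k)}{q_k}\quad(k\in B_i),\qquad(\mathcal Gg)_k=\frac{g_k}{q_k}\quad(k\notin B_i).
$$
By the maximum principle,
\begin{equation}\label{Gb}
\sup_X|(\mathcal Gg)_k|\le C(1+k^2)\sup_X|g_k| .
\end{equation}

Let $\mathcal P_1g\in\mathcal W_s$ have Fourier coefficients $g_k(\theta_k)$ at $k\in\bigcup_iB_i$, and their complex conjugates at $-k$. This is well defined because the sets $\pm B_i$ are disjoint, and $|\mathcal P_1g|_s\le2|g|_s$. Let
$$
\mathcal P_2g=q_0\,\big(e^{-f-f^+}\mathcal Gg\big)_0=g_0+q_0\,\big((e^{-f-f^+}-1)\mathcal Gg\big)_0 .
$$
By \eqref{Gb}, $|\mathcal Gg|_0\le C|g|_s$, so the last term is $O(|f|_s|g|_s)$. Therefore the real linear map
$$
(w,\eta)\mapsto\big(\mathcal P_1(e^{2f}(w-\eta)),\ -\mathcal P_2(e^{2f}(w-\eta))\big)
$$
differs from the identity by $O(|f|_s)$ in norm. For small $\varepsilon_0$ we can thus choose $w$ and $\eta$, with $|w|_s+|\eta|_s\le C|r|_s$, so that $g=e^{2f}(r+w-\eta)$ satisfies $\mathcal P_1g=0$ and $\mathcal P_2g=0$.

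Since $\mathcal P_1g=0$, the function $Y=-\mathcal Gg$ solves the first equation in \eqref{system}. Since $\mathcal P_2g=0$ and $q_0$ has no zeros, the right side of the second equation has zero mean, and we solve it by Fourier series. By \eqref{Gb} and \eqref{udc}, the two steps lose two and four derivatives. This gives the bound on $u$.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}
Let $s_n=2h+2^{-n}h$. Start with $f_0=0$, $v_0=2\lambda\cos2\pi x$ and $E_0=2\cos2\pi\theta$; here subscripts denote the step of the iteration. Given $(f_n,v_n,E_n)$, put $r_n=\cF(f_n)+v_n-E_n$. Apply Lemma \ref{lin} with $s=s_n$ and $s'=s_{n+1}$, and set
$$
(f_{n+1},v_{n+1},E_{n+1})=(f_n+u,\ v_n+w,\ E_n+\eta).
$$
Then $r_{n+1}=\cF(f_n+u)-\cF(f_n)-D\cF(f_n)u$. As long as $|f_n|_{s_n}\le\varepsilon_0$ and $|u|_{s_{n+1}}\le1$, we have
$$
|u|_{s_{n+1}}\le C2^{6n}|r_n|_{s_n},\qquad|r_{n+1}|_{s_{n+1}}\le C2^{12n}|r_n|_{s_n}^2 .
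$$
Since $|r_0|_{s_0}=2\lambda e^{6\pi h}$, induction shows that for $\lambda<\lambda_0(h,\gamma)$ these conditions persist and $|r_n|_{s_n}\le2^{-13n}|r_0|_{s_0}$. So the iteration converges in $\mathcal A_{2h}$ to a solution of \eqref{bloch}, with $v-v_0\in\mathcal W_{2h}$ and $|v-v_0|_{2h}\le C\lambda$. The function $v-v_0$ has no Fourier modes in $[-N,N]$. Hence $v$ is non-constant, and $\|v-v_0\|_h\le C\lambda e^{-2\pi hN}<\varepsilon$ if $N$ is large.

Fix $i$. By \eqref{bloch}, for every $\theta\in\frac12I_i$ the sequence
$$
u_n=e(n\theta)\,e^{f(\theta,n\alpha_i)}
$$
is a bounded nonzero solution of $H_{v,\alpha_i,0}u=E(\theta)u$. Thus $E(\theta)\in\Sigma_{v,\alpha_i}$. These sequences are almost periodic, with frequencies in $\theta+\alpha_i\Z+\Z$. So three values of $\theta$ that are distinct modulo $\alpha_i\Z+\Z$ give linearly independent sequences. Since a second order equation has only two independent solutions, the continuous function $E(\theta)$ is not constant on $\frac12I_i$. Its range is a nondegenerate interval in $\Sigma_{v,\alpha_i}$, and $\alpha_i\in\cX(v)$. \qed

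\end{document}
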